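\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Computation}[Theorem]{Computation}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\wt}{wt}
\newcommand{\fm}{\mathfrak{m}}

\title{Counterexamples and Sharp Lower Bounds for the Total Betti Numbers of Graded Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture that goes back to a question of Charalambous, Evans and Miller says that the Betti numbers of a graded module of codimension $c$ over a polynomial ring add up to at least $2^c+2^{c-1}$, unless the module is a complete intersection. We disprove it over every field of characteristic other than $2$. In characteristic $0$ it fails for all $c\geq 36$, it fails for cyclic modules for all $c\geq 41$, and no bound $\lambda 2^c$ with $\lambda>1$ can replace it. Boocher and Wigglesworth proved that $\beta(M)\geq\beta_0(M)(2^c+2^{c-1})$ when $c\geq3$, $M$ is generated in degree $0$, and $\reg(M)\leq 2a-2$, where $a\geq 2$ is the least degree of a first syzygy. We find the optimal constant under their hypothesis, which is asymptotic to $\sqrt{8c/\pi}\,2^c$. For $c\geq 6$ we extend their inequality to $\reg(M)\leq 3a-3$, and this range is optimal for every $a$.
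\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, let $S=k[x_1,\ldots,x_n]$ have its standard grading and homogeneous maximal ideal $\fm$, and let $M$ be a nonzero finitely generated graded $S$-module of codimension $c$. Write $\beta(M)=\sum_i\beta_i(M)$ for its total Betti number. The inequality $\beta(M)\geq 2^c$ was proved by Walker \cite{W} when $\chr k\neq2$, and by VandeBogert and Walker \cite{VW} in characteristic $2$. It is an equality when $M$ is a complete intersection, that is, a quotient of $S$ by a regular sequence.

Charalambous, Evans and Miller \cite{CEM} asked, for modules of finite length, whether every module that is not a complete intersection satisfies
\begin{equation}\label{eq:CEM}
\beta(M)\geq 2^c+2^{c-1}.
\end{equation}
The answer is yes for finite length modules when $n\leq4$ \cite{CEM}, for multigraded modules of finite length \cite{C}, for quotients by monomial ideals \cite{BSe}, for modules of low regularity \cite{BW}, and for Gorenstein algebras of codimension $5$ or $6$ with a pure resolution \cite{BHW}. The general statement appears as an open problem in \cite[Main Conjecture (2)]{BHW}; see also the survey \cite{BG}. Our first theorem shows that it is false.

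\begin{Theorem}\label{thm:counter}
Suppose that $\chr k\neq2$. For all sufficiently large $n$ there is a graded $S$-module $M\neq0$ of finite length which is not a complete intersection and satisfies
$$\beta(M)<2^n+2^{n-1}.$$
If $\chr k\neq 2,3$, one can take $M=S/I$, where $I\subseteq\fm^2$ is generated by monomials and binomials. If $\chr k=0$, then more precisely:
\begin{enumerate}[\rm(a)]
\item for every $n\geq36$ there is such a module which also satisfies $\beta(M)<(1+21/n)\,2^n$;
\item for every $n\geq41$ there is such an ideal which also satisfies $\beta(S/I)<(1+3.2/\sqrt n)\,2^n$.
\end{enumerate}
\end{Theorem}

Thus in characteristic $0$ Walker's bound remains asymptotically sharp after complete intersections are excluded. Localizing at $\fm$ gives counterexamples over regular local rings as well. The ideals are explicit. In $\mathbb Q[x_1,\ldots,x_{20},y_1,\ldots,y_{20},t]$ put $s=x_1\cdots x_{20}y_1\cdots y_{20}$ and
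$$I=(x_i^2,\ y_i^2,\ x_it^{38},\ y_it^{38}-s/x_i \ :\ 1\leq i\leq 20)+(t^{76}).$$
This ideal has height $41$, it is not a complete intersection, and $\beta(S/I)<1.49\cdot2^{41}$.

Since \eqref{eq:CEM} needs a further hypothesis, it is natural to ask how weak that hypothesis can be. Suppose that $M$ is generated in degree $0$ and that the least degree of a first syzygy is $a\geq2$. When $\reg(M)\leq2a-2$, Erman \cite{E} proved that $\beta_i(M)\geq\beta_0(M)\binom ci$. Under the same hypothesis, the main theorem of Boocher and Wigglesworth \cite[Theorem 1.1]{BW} gives $\beta(M)\geq\beta_0(M)(2^c+2^{c-1})$ for $c\geq3$. We determine both the optimal range and the optimal constant in that theorem, over any field.

\begin{Theorem}\label{thm:range}
Suppose that $M$ is generated in degree $0$, has codimension $c\geq6$, and has least first syzygy degree $a\geq2$. If $\reg(M)\leq3a-3$, then
$$\beta(M)\geq\beta_0(M)(2^c+2^{c-1}).$$
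The statement is false for $c=5$. Moreover, for each fixed $a\geq2$ and all large $c$ there are such modules with $\reg(M)=3a-2$ and $\beta(M)/\beta_0(M)=O(2^c/\sqrt c)$.
\end{Theorem}

\begin{Theorem}\label{thm:constant}
Suppose that $M$ is generated in degree $0$, has codimension $c\geq3$, and has least first syzygy degree $a\geq2$. If $\reg(M)\leq2a-2$, then $\beta(M)\geq\beta_0(M)\,\tau(c)$, where
$$\tau(c)=2+(c+2)\binom{c+1}{\lfloor (c+1)/2\rfloor}-\binom{c+3}{\lfloor (c+3)/2\rfloor}.$$
For every $c\geq 3$, equality holds for some such module.
\end{Theorem}

For $c=3,4,5,6,7$ we have $\tau(c)=12,27,72,156,380$, while $2^c+2^{c-1}=12,24,48,96,192$. The improvement is strict for all $c\geq4$, and $\tau(c)\sim\sqrt{8c/\pi}\,2^c$.

The closest precedent for Theorem \ref{thm:counter} is the work of Iyengar and Walker \cite{IW}. They used a Lefschetz element of an exterior algebra to build free complexes whose homology is two copies of $k$ and whose total rank is much less than $2^n$. These complexes are not resolutions, and by Walker's theorem no resolution of a finite length module is that small. Our contribution is to cancel the unwanted homology against the socle and the generator of a complete intersection, which adds only $2^n$ to the rank. The method gives nothing in characteristic $2$, where such small complexes do not exist \cite{V}. We do not settle \eqref{eq:CEM} in that characteristic or for $5\leq c\leq35$, and we make no claim about the Buchsbaum-Eisenbud-Horrocks conjecture $\beta_i(M)\geq\binom ci$.

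For Theorems \ref{thm:range} and \ref{thm:constant} we follow \cite{E,BW} in using Boij-S\"oderberg theory to pass to pure diagrams. Those papers, and the more recent \cite{E2}, estimate the entries of a pure diagram one at a time. We instead write the sum of the entries as a weighted $\ell^1$-norm and bound it by duality.

\section{Koszul and Boij-S\"oderberg Basics}

This section fixes notation and states the two technical theorems from which the results above follow. The first example contains the main idea.

\begin{Example}\label{ex:N}
Let $R=k[x_1,\ldots,x_m,y_1,\ldots,y_m]$ and $A=R/(x_i^2,y_i^2:1\leq i\leq m)$. The socle of $A$ is spanned by $s=\prod x_iy_i$. Remove $s$ and attach a new generator $z$ by setting
$$N=A/(s)\oplus kz,\qquad x_iz=0,\qquad y_iz=s/x_i.$$
This is an $R$-module, since each $s/x_i$ lies in the socle of $A/(s)$. It is built from $A$ and two copies of $k$, so the obvious estimate is $\beta(N)\leq3\cdot4^m$. We will see that in characteristic $0$ the contributions of the two copies of $k$ almost cancel, leaving $\beta(N)\leq4^m+\binom{2m+2}{m+1}$.
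\end{Example}

Let $\Lambda$ be the exterior algebra on generators $e_1,\ldots,e_n$ of degree $1$. A \textbf{$\Lambda$-complex} is a graded free right $\Lambda$-module of finite rank with a $\Lambda$-linear differential of degree $1$. All maps of $\Lambda$-modules satisfy $\phi(v\lambda)=\phi(v)\lambda$, so they are determined by their values on a basis. To keep the two gradings apart, we call the internal grading of an $S$-module its \textbf{weight} when working with $\Lambda$-complexes.

The Koszul complex of a graded $S$-module $M$ of finite length is the $\Lambda$-complex
$$K(M)=M\otimes_k\Lambda,\qquad \partial v=\sum_i(x_iv)e_i\quad(v\in M).$$
Since $H^i(K(M))\cong\operatorname{Tor}^S_{n-i}(M,k)$, we have $\beta(M)=\dim_kH(K(M))$. Conversely, suppose that a $\Lambda$-complex has a basis in degree $0$, and let $M$ be the $k$-span of that basis. Then $\partial v=\sum(X_iv)e_i$ for linear operators $X_i$ on $M$, and $\partial^2=0$ says that the $X_i$ commute. So $M$ is an $S$-module and the complex is $K(M)$. This is the elementary part of the Bernstein-Gel'fand-Gel'fand correspondence; see \cite{EFS}.

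\begin{Remark}\label{rem:moves}
We use two operations on modules of finite length.
\begin{enumerate}[(i)]
\item If $M$ is graded with respect to positive integer weights $\wt x_i$, then base change along the free extension $x_i\mapsto x_i^{\wt x_i}$ gives a standard graded module with the same Betti numbers.
\item Passing from $M$ to the $S[t]$-module $M\otimes_kk[t]/(t^2)$ doubles the total Betti number.
\end{enumerate}
Both preserve the last Betti number, which is the dimension of the socle. A module whose socle has dimension at least $2$ is not a complete intersection.
\end{Remark}

\begin{Definition}
Let $\Lambda_m$ be the exterior algebra on $e_1,\ldots,e_m,f_1,\ldots,f_m$, where $e_i$ corresponds to $x_i$ and $f_i$ to $y_i$. Put $\omega=\sum e_if_i$. Let $C$ be the $\Lambda_m$-complex with basis $z,w$, where
$$\deg z=0,\qquad\deg w=-1,\qquad\partial z=-w\omega,\qquad\partial w=0.$$
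We set
$$\varepsilon_m=\frac{\dim_kH(C)}{4^m}=\frac{2\dim_k\ker(\omega\colon\Lambda_m\to\Lambda_m)}{4^m}.$$
\end{Definition}

This $C$ is the exterior algebra form of the complex of Iyengar and Walker \cite{IW}. The first technical theorem turns it into modules.

\begin{Theorem}\label{thm:construction}
Let $k$ be any field and let $m\geq2$.
\begin{enumerate}[\rm(a)]
\item Let $S=k[x_1,\ldots,x_m,y_1,\ldots,y_m,t]$, let $s=\prod x_iy_i$, and let
$$I=(x_i^2,\ y_i^2,\ x_it^{2m-2},\ y_it^{2m-2}-s/x_i\ :\ 1\leq i\leq m)+(t^{4m-4}).$$
Then $\beta(S/I)\leq(1+\varepsilon_m)\,2^{2m+1}$.
\item Over a polynomial ring in $4m$ variables there is a graded module $M$ with $\beta(M)\leq(1+\varepsilon_m^2)\,2^{4m}$.
\end{enumerate}
In both cases the module has finite length and its socle has dimension at least $m$.
\end{Theorem}

We turn to pure diagrams. A \textbf{degree sequence} is a sequence of integers $D\colon 0=d_0<d_1<\cdots<d_n$. Put $\reg(D)=d_n-n$, and define the Herzog-K\"uhl numbers \cite{HK} and their sum by
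$$\pi_0(D)=1,\qquad\pi_i(D)=\prod_{\substack{1\leq j\leq n\\ j\neq i}}\frac{d_j}{|d_j-d_i|}\quad(1\leq i\leq n),\qquad\sigma(D)=\sum_{i=0}^n\pi_i(D).$$
The \textbf{pure diagram} $B(D)$ has $\beta_{i,d_i}=\pi_i(D)$ and all other entries zero.

\begin{Theorem}[Eisenbud-Schreyer \cite{ES}, Boij-S\"oderberg \cite{BSo}]\label{thm:BS}
The Betti diagram of a finitely generated graded $S$-module of codimension $c$ that is generated in degree $0$ is a positive rational combination of pure diagrams $B(D)$, where each $D\colon0<d_1<\cdots<d_l$ has $l\geq c$. Conversely, for each $D\colon 0<d_1<\cdots<d_n$, some positive multiple of $B(D)$ is the Betti diagram of a finite length module over $k[x_1,\ldots,x_n]$.
\end{Theorem}

The second technical theorem concerns the function $\sigma$.

\begin{Theorem}\label{thm:pure}
Let $D\colon0<d_1<\cdots<d_n$ be a degree sequence with $a=d_1\geq2$.
\begin{enumerate}[\rm(a)]
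\item If $n\geq3$ and $\reg(D)\leq2a-2$, then $\sigma(D)\geq\tau(n)$. Equality holds when
$\{d_1,\ldots,d_n\}=\{2,\ldots,n+2\}\setminus\{2+\lfloor n/2\rfloor\}$.
\item If $n\geq6$ and $\reg(D)\leq3a-3$, then $\sigma(D)\geq2^n+2^{n-1}$.
\item For fixed $a$ and all large $n$, one can choose $D$ with $\reg(D)=3a-2$ and $\sigma(D)=O(2^n/\sqrt n)$.
\end{enumerate}
\end{Theorem}

\section{Reduction to Theorems \ref{thm:construction} and \ref{thm:pure}}

Here we derive the results of the introduction from Theorems \ref{thm:construction} and \ref{thm:pure}. Those two theorems are proved in Sections \ref{sec:construction} and \ref{sec:pure}, which are independent of each other.

\subsection{Proof of Theorem \ref{thm:counter}}

We first need to know that $\varepsilon_m$ is small.

\begin{Lemma}\label{lem:epsilon}
If $\chr k=0$, then $\varepsilon_m=4^{-m}\binom{2m+2}{m+1}<4/\sqrt{\pi(m+1)}$. If $\chr k=p>2$, then $\varepsilon_m\leq2/p+2\cos^{2m}\bigl(\frac{\pi}{2p}\bigr)$.
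\end{Lemma}

\begin{proof}
In characteristic $0$, the dimensions of the kernel and cokernel of $\omega$ on $\Lambda_m$ add up to $\binom{2m+2}{m+1}$ by \cite[Proposition 2.1]{IW}. The inequality is the usual estimate $\binom{2j}j<4^j/\sqrt{\pi j}$.

In characteristic $p$ we count Jordan blocks, using the standard device of quantum dimension. Let $J_l=k[u]/(u^l)$, and let $u$ act on tensor products by $u\otimes1+1\otimes u$. With $u$ acting as $\omega$, we have $\Lambda_m\cong(J_2\oplus J_1\oplus J_1)^{\otimes m}$. For $l\geq2$, multiplication by $u+v$ on $k[u,v]/(u^2,v^l)$ has a two-dimensional cokernel, so it has two Jordan blocks. Also $(u+v)^l=luv^{l-1}$ and $(u+v)^{l+1}=0$. Together with the trivial case $l=1$, this gives
$$J_2\otimes J_l\cong J_{l-1}\oplus J_{l+1}\quad(1\leq l<p),\qquad J_2\otimes J_p\cong J_p\oplus J_p.$$
Define $\theta(J_l)=\sin(\pi l/p)/\sin(\pi/p)$ for $0\leq l\leq p$, and extend $\theta$ additively. Then $\theta(J_2\otimes V)=2\cos(\pi/p)\theta(V)$, and hence
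$$\theta(\Lambda_m)=(2+2\cos(\pi/p))^m=4^m\cos^{2m}\Bigl(\frac{\pi}{2p}\Bigr).$$
Since $\theta(J_p)=0$ and $\theta(J_l)\geq1$ for $1\leq l<p$, at most $\theta(\Lambda_m)$ blocks of $\Lambda_m$ have size less than $p$. At most $4^m/p$ blocks have size $p$. The total number of blocks is $\dim_k\ker\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $n\geq8$. By Theorem \ref{thm:construction} and Remark \ref{rem:moves}(ii), there are finite length graded $S$-modules $M$ and $S/I$, neither a complete intersection, with $I$ of the stated form and
$$\beta(M)\leq\bigl(1+\varepsilon_{\lfloor n/4\rfloor}^2\bigr)2^n,\qquad\beta(S/I)\leq\bigl(1+\varepsilon_{\lfloor(n-1)/2\rfloor}\bigr)2^n.$$
In characteristic $p>2$, Lemma \ref{lem:epsilon} gives $\limsup\varepsilon_m\leq2/p$. This suffices, because $4/p^2<1/2$ for $p\geq3$ and $2/p<1/2$ for $p\geq5$.

In characteristic $0$ we have $\varepsilon_{m+1}/\varepsilon_m=(2m+3)/(2m+4)<1$, and
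$$\varepsilon_9^2=\Bigl(\frac{184756}{4^9}\Bigr)^2<0.497,\qquad\varepsilon_{20}=\frac{538257874440}{4^{20}}<0.49.$$
So $M$ violates \eqref{eq:CEM} for $n\geq36$, and $S/I$ violates it for $n\geq41$. Finally, Lemma \ref{lem:epsilon} gives $\varepsilon^2_{\lfloor n/4\rfloor}<64/(\pi n)<21/n$ and $\varepsilon_{\lfloor(n-1)/2\rfloor}<\sqrt{32/(\pi n)}<3.2/\sqrt n$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:range} and \ref{thm:constant}}

\begin{proof}[Proof of the inequalities]
Write the Betti diagram of $M$ as $\sum\lambda_DB(D)$ with $\lambda_D>0$, as in Theorem \ref{thm:BS}. Then
$$\beta_0(M)=\sum\lambda_D,\qquad\beta(M)=\sum\lambda_D\,\sigma(D),$$
and each $D$ that occurs has $d_1\geq a$ and $\reg(D)\leq\reg(M)$. Let $D'$ be the truncation $0<d_1<\cdots<d_c$ of $D$. Then $\reg(D')\leq\reg(D)$. Also $\sigma(D')\leq\sigma(D)$, since for $1\leq i\leq c$ the truncation removes from $\pi_i$ only factors $d_j/(d_j-d_i)>1$.

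Under the hypotheses of Theorem \ref{thm:range} we have $\reg(D')\leq3d_1-3$, so $\sigma(D')\geq2^c+2^{c-1}$ by Theorem \ref{thm:pure}(b). Under those of Theorem \ref{thm:constant} we have $\reg(D')\leq2d_1-2$, so $\sigma(D')\geq\tau(c)$ by Theorem \ref{thm:pure}(a). Summing over $D$ gives both inequalities.
\end{proof}

\begin{proof}[Proof of sharpness]
By Theorem \ref{thm:BS}, each $D\colon0<d_1<\cdots<d_c$ comes from a module of codimension $c$ with $a=d_1$, $\reg(M)=\reg(D)$ and $\beta(M)/\beta_0(M)=\sigma(D)$. Parts (a) and (c) of Theorem \ref{thm:pure} therefore give the last assertions of Theorems \ref{thm:constant} and \ref{thm:range}. For $c=5$ take $D=(0,2,3,5,7,8)$. Here $a=2$, $\reg(D)=3$, and
\begin{equation*}
\sigma(D)=1+\tfrac{28}3+14+\tfrac{28}3+6+\tfrac73=42<48.\qedhere
\end{equation*}
\end{proof}

\begin{Remark}
The second binomial coefficient in $\tau(c)$ is at most four times the first, and the first is at least $2^{c+1}/\sqrt{2c+4}$. Hence $\tau(c)>2^{c+1}(c-2)/\sqrt{2c+4}>2^c+2^{c-1}$ for $c\geq5$. The asymptotic formula for $\tau(c)$ follows from Stirling's formula.
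\end{Remark}

\section{Proof of Theorem \ref{thm:construction}}\label{sec:construction}

We connect $C$ to the Koszul complex of a complete intersection by explicit maps. We then divide by an acyclic subcomplex to remove the basis elements outside degree $0$.

\medskip
\noindent\textbf{Main Notation:} Fix $m\geq2$, and let $R$, $A$ and $s$ be as in Example \ref{ex:N}. The squarefree monomials form a $\Lambda_m$-basis of $K(A)$. Define maps of degrees $0$, $1$ and $0$ respectively by
\begin{align*}
\alpha&\colon K(A)\to C, & \alpha(1)&=z, & \alpha(x_i)&=wf_i,\\
\gamma&\colon C\to K(A), & \gamma(z)&=\textstyle\sum_i(s/x_i)f_i, & \gamma(w)&=s,\\
h&\colon K(A)\to K(A), & h(1)&=\textstyle\sum_i s/(x_iy_i), & h(x_i)&=s/y_i,
\end{align*}
where $\alpha$ and $h$ vanish on all other monomials. We write $[\partial,\phi]=\partial\phi-(-1)^{\deg\phi}\phi\partial$.

\begin{Lemma}\label{lem:maps}
These maps satisfy
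$$[\partial,\alpha]=0,\qquad[\partial,\gamma]=0,\qquad[\partial,h]=\gamma\alpha,\qquad\alpha\gamma=0,\quad \alpha h=0,\quad h\gamma=0,\quad h^2=0.$$
\end{Lemma}

\begin{proof}
We have $\alpha\partial(1)=\sum wf_ie_i=-w\omega=\partial\alpha(1)$. Both $\alpha\partial$ and $\partial\alpha$ vanish on every other monomial. Next,
$$\partial\gamma(z)=\sum se_if_i=s\omega=-\gamma\partial(z),\qquad\partial\gamma(w)=0=\gamma\partial(w).$$
For the third identity,
\begin{align*}
(\partial h-h\partial)(1)&=\sum\bigl((s/y_i)e_i+(s/x_i)f_i\bigr)-\sum(s/y_i)e_i=\gamma\alpha(1),\\
(\partial h-h\partial)(x_i)&=sf_i=\gamma\alpha(x_i),
\end{align*}
and both sides vanish on the remaining monomials. Finally, the images of $\gamma$ and $h$ involve only products of at least $2m-2\geq2$ variables, and $\alpha$ and $h$ kill all such monomials.
\end{proof}

Only $\gamma$ is needed for the cyclic example.

\begin{proof}[Proof of Theorem \ref{thm:construction}\,{\rm(a)}]
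Give $P=K(A)\oplus C$ the differential
$$\delta=\begin{pmatrix}\partial&\gamma\\0&\partial\end{pmatrix},$$
which squares to zero because $[\partial,\gamma]=0$. Then $K(A)$ is a subcomplex with quotient $C$. As $A$ is a complete intersection,
$$\dim_kH(P)\leq\dim_kH(K(A))+\dim_kH(C)=(1+\varepsilon_m)4^m.$$
Since $\delta(w)=s$, the subcomplex $Q=w\Lambda_m\oplus s\Lambda_m$ is acyclic. The quotient $P/Q$ has a basis consisting of $z$ and the squarefree monomials other than $s$, and in it $\delta(z)=\sum(s/x_i)f_i$. So $P/Q=K(N)$ for the module $N$ of Example \ref{ex:N}. Hence $N$ has total Betti number at most $(1+\varepsilon_m)4^m$ over $R$.

We now make $N$ cyclic. It is generated over $R$ by $1$ and $z$, subject to the relations
$$x_i^2\cdot1=y_i^2\cdot1=s\cdot1=0,\qquad x_iz=0,\qquad y_iz=(s/x_i)\cdot1.$$
Every product of two variables kills $z$, and $s/x_i$ is a product of $2m-1\geq2$ variables. So $1\mapsto z$, $z\mapsto0$ defines an endomorphism of $N$. Let a new variable $u$ act by this endomorphism. Then $N$ is a cyclic $R[u]$-module annihilated by
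$$J=(x_i^2,\ y_i^2,\ x_iu,\ y_iu-s/x_i\ :\ 1\leq i\leq m)+(u^2).$$
We have $s=y_1(x_1u)-x_1(y_1u-s/x_1)\in J$. Thus $R[u]/J$ is spanned by $u$ and the squarefree monomials of $R$ other than $s$, and comparing dimensions gives $N\cong R[u]/J$.

The Koszul complex of $N$ over $R[u]$ is, up to shift, the mapping cone of $u$ on $K(N)$. Therefore $R[u]/J$ has total Betti number at most $2(1+\varepsilon_m)4^m$ over $R[u]$. Its socle contains the $m$ independent elements $s/x_i$. The ideal $J$ is homogeneous when $u$ has weight $2m-2$ and the other variables have weight $1$. Substituting $u=t^{2m-2}$ as in Remark \ref{rem:moves}(i) turns $J$ into $I$.
\end{proof}

For part (b) we use the tensor product of two copies of $C$. Its basis occupies three degrees, so there are two basis elements to remove. One cancels against the socle of a complete intersection and the other against its generator.

\begin{proof}[Proof of Theorem \ref{thm:construction}\,{\rm(b)}]
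\emph{Step 1: the complex.} Take a second set of variables $x_i',y_i'$, with exterior algebra $\Lambda_m'$ and complex $C'$ on the basis $z',w'$. Put
$$A'=k[x_1',\ldots,x_m',y_1',\ldots,y_m']/(x_i'^{\,2},\ y_i' : 1\leq i\leq m),\qquad s'=x_1'\cdots x_m'.$$
Define $\alpha'\colon K(A')\to C'$ and $\gamma'\colon C'\to K(A')$ by the same formulas as $\alpha$ and $\gamma$. The first two computations in Lemma \ref{lem:maps} apply unchanged, so $[\partial,\alpha']=0$ and $[\partial,\gamma']=0$.

We take tensor products over $k$ with the usual sign rule, and we let $\Lambda=\Lambda_m\otimes\Lambda_m'$. Set $K=K(A)\otimes K(A')=K(A\otimes A')$ and
$$\tilde\alpha=\alpha\otimes\alpha',\qquad\tilde\gamma=\gamma\otimes\gamma',\qquad\tilde h=h\otimes\gamma'\alpha'.$$
These maps are $\Lambda$-linear of degrees $0$, $2$ and $1$. By Lemma \ref{lem:maps},
\begin{equation}\label{eq:relations}
\partial\tilde\alpha=\tilde\alpha\partial,\qquad\partial\tilde\gamma=\tilde\gamma\partial,\qquad\partial\tilde h+\tilde h\partial=\gamma\alpha\otimes\gamma'\alpha'=\tilde\gamma\tilde\alpha.
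\end{equation}
The composites $\tilde\alpha\tilde\gamma$, $\tilde\alpha\tilde h$, $\tilde h\tilde\gamma$ and $\tilde h^2$ vanish, because their first tensor factors do.

Let $E$ be $C\otimes C'$ with all degrees raised by $1$. On $P=K\oplus E$ consider the map of degree $1$
$$\delta=\begin{pmatrix}\partial-\tilde h&\tilde\gamma\\ \tilde\alpha&-\partial\end{pmatrix}.$$
The vanishing of those four composites and \eqref{eq:relations} give
$$\delta^2=\begin{pmatrix}\tilde\gamma\tilde\alpha-\partial\tilde h-\tilde h\partial&\partial\tilde\gamma-\tilde\gamma\partial\\ \tilde\alpha\partial-\partial\tilde\alpha&0\end{pmatrix}=0.$$

\emph{Step 2: weights.} Let $d$ be a positive integer. Give $x_i,y_i,x_i'$ weight $1$ and $y_i'$ weight $d$. Give each exterior generator the negative of the weight of its variable, and put
$$\wt z=\wt z'=0,\qquad\wt w=2,\qquad\wt w'=d+1.$$
Then $\partial$, $\alpha$ and $\alpha'$ preserve weight. The maps $\gamma$ and $h$ change it by $2m-2$, and $\gamma'$ changes it by $m-1-d$. So $\tilde\alpha$ preserves weight, while $\tilde\gamma$ and $\tilde h$ change it by $3m-3-d$. We use two different values of $d$.

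\emph{Step 3: the size of the homology.} Take $d=1$, and add $1$ to all weights on $E$. Now $\tilde\alpha$, $\tilde\gamma$ and $\tilde h$ raise weight by $1$, $3m-5$ and $3m-4$, all of which are positive. The subspaces of weight at least $j$ therefore form a finite filtration of $P$ by subcomplexes of vector spaces. The associated graded complex is $(K,\partial)\oplus(E,-\partial)$. Since $A\otimes A'$ is a complete intersection, the K\"unneth formula gives
$$\dim_kH(P)\leq2^{4m}+(4^m\varepsilon_m)^2=(1+\varepsilon_m^2)2^{4m}.$$

\emph{Step 4: the module.} The only basis elements of $P$ outside degree $0$ are $z\otimes z'$, in degree $1$, and $w\otimes w'$, in degree $-1$. We have
$$\delta(1\otimes1)\in z\otimes z'+K,\qquad\delta(w\otimes w')=-s\otimes s'.$$
So we may replace $z\otimes z'$ by $\delta(1\otimes1)$ in the basis. The four basis elements
$$1\otimes1,\qquad\delta(1\otimes1),\qquad w\otimes w',\qquad s\otimes s'$$
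then span an acyclic $\Lambda$-subcomplex $Q$, and $P/Q$ has a basis in degree $0$. Thus $P/Q=K(M)$ for a finite-dimensional module $M$ over the polynomial ring in all $4m$ variables.

Now take $d=3m-3$ in Step 2, with no shift of weights on $E$. Then $\delta$ preserves weight and $Q$ is homogeneous. So $M$ is graded with respect to positive weights on the variables, and
$$\beta(M)=\dim_kH(P/Q)=\dim_kH(P)\leq(1+\varepsilon_m^2)2^{4m}.$$
Since $\alpha$ and $h$ kill $s/x_i$, we have $\delta((s/x_i)\otimes s')=(s\otimes s')e_i\in Q$. Hence the $m$ basis elements $(s/x_i)\otimes s'$ lie in the socle of $M$. Remark \ref{rem:moves}(i) converts $M$ into a standard graded module with the same Betti numbers.
\end{proof}

\section{Proof of Theorem \ref{thm:pure}}\label{sec:pure}

We describe a degree sequence by the integers it omits. This expresses $\sigma(D)$ as a weighted sum of the absolute values of one polynomial.

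\medskip
\noindent\textbf{Main Notation:} Let $a=d_1$, and let $r\geq1$ be an integer with $\reg(D)\leq a+r-1$. Put $L=n+r-1$. Then $d_1,\ldots,d_n$ lie in $\{a,\ldots,a+L\}$ and omit exactly $r$ of its elements, say $g_1,\ldots,g_r$. Set
$$q(y)=\prod_{l=1}^r\Bigl(1-\frac y{g_l}\Bigr),\qquad\kappa=\frac{(a+L)!}{(a-1)!\,L!}.$$
If $d_i=a+j$, then
$$\pi_i(D)=\prod_{\substack{a\leq y\leq a+L\\ y\neq d_i}}\frac y{|y-d_i|}\cdot\prod_{l=1}^r\frac{|g_l-d_i|}{g_l}=\kappa\binom Lj\frac{|q(a+j)|}{a+j}.$$
Since $q$ vanishes at the omitted integers,
\begin{equation}\label{eq:norm}
\sigma(D)=1+\kappa\sum_{j=0}^L\binom Lj\frac{|q(a+j)|}{a+j}.
\end{equation}

\begin{Definition}
For real polynomials, write $V\preceq W$ if each coefficient of $V$ is at most the corresponding coefficient of $W$ in absolute value. We use this only when $W$ is a power of $1+t$, and such relations may be multiplied. Call $U=\sum_{x=0}^{n-1}u_xt^x$ \textbf{admissible} if $(1-t)^rU\preceq(1+t)^L$. For real $x\geq0$ define
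$$F(x)=\kappa\int_0^1t^{a+x-1}(1-t)^r\,dt=\frac{\kappa\,r!}{(a+x)(a+x+1)\cdots(a+x+r)}.$$
\end{Definition}

\begin{Lemma}\label{lem:dual}
If $U$ is admissible, then
\begin{equation}\label{eq:dual}
\sigma(D)\geq1+\sum_{x=0}^{n-1}u_xF(x).
\end{equation}
If in addition $u_x=u_{n-1-x}\geq0$ for all $x$, then
\begin{equation}\label{eq:mid}
\sigma(D)\geq1+U(1)\,F\bigl(\tfrac{n-1}2\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
Write $(1-t)^rU=\sum v_jt^j$. This polynomial vanishes to order at least $r$ at $t=1$, so $\sum v_jp(j)=0$ for every polynomial $p$ of degree less than $r$. Now $(q(y)-1)/y$ has degree less than $r$, and $|v_j|\leq\binom Lj$. So \eqref{eq:norm} gives
$$\sigma(D)-1\geq\kappa\sum_jv_j\frac{q(a+j)}{a+j}=\kappa\sum_j\frac{v_j}{a+j}=\kappa\int_0^1t^{a-1}(1-t)^rU(t)\,dt.$$
This is \eqref{eq:dual}. The integral formula shows that $F$ is convex, and \eqref{eq:mid} follows.
\end{proof}

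Most of our admissible polynomials are built from the polynomials $U_l$ defined by
$$(1-t)U_l=\sum_{j=0}^l\sgn(l-2j)\binom ljt^j\ \preceq\ (1+t)^l.$$
The coefficients of $U_l$ are the partial sums of the signed binomial coefficients displayed here. So $U_l$ is palindromic of degree $l-1$, with nonnegative coefficients.

\begin{proof}[Proof of Theorem \ref{thm:pure}\,{\rm(a)}]
Take $r=a-1$. Then $U_n$ is admissible, and for $x=0,\ldots,n-1$ we have
$$F(x)=\frac{(2a+n-2)!\,(a+x-1)!}{(a+n-2)!\,(2a+x-1)!}=\prod_{j=x+1}^{n-1}\Bigl(1+\frac a{a+j-1}\Bigr).$$
Each factor is a nondecreasing function of $a$. Hence the right side of \eqref{eq:dual} for $U=U_n$ is smallest when $a=2$. There it equals
$$1+(n+1)(n+2)\sum_{j=0}^n\frac{\sgn(n-2j)}{j+2}\binom nj=2+\sum_{j=-2}^n\sgn(n-2j)\left[(n+2)\binom{n+1}{j+1}-\binom{n+2}{j+2}\right],$$
where we used that the bracket is $0$ for $j=-1$ and $-1$ for $j=-2$. By the symmetry of binomial coefficients only central terms survive:
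$$\sum_{j=-2}^n\sgn(n-2j)\binom{n+1}{j+1}=\binom{n+1}{\lfloor\frac{n+1}2\rfloor},\qquad\sum_{j=-2}^n\sgn(n-2j)\binom{n+2}{j+2}=\binom{n+3}{\lfloor\frac{n+3}2\rfloor}.$$
Thus $\sigma(D)\geq\tau(n)$. If $a=2$ and $g_1=2+\lfloor n/2\rfloor$, then $\sgn(n-2j)q(2+j)=|q(2+j)|$ for all $j$. In that case the one inequality in the proof of \eqref{eq:dual} is an equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}\,{\rm(c)}]
Take $r=2a-1$, and let $g_1,\ldots,g_r$ be consecutive integers within distance $r$ of $a+L/2$. For large $n$ the resulting sequence has $d_1=a$ and $d_n=a+L$, so $\reg(D)=3a-2$. With constants depending only on $a$, we have
$$\kappa=O(n^a),\qquad|q(a+j)|=O\bigl(n^{-r}(1+|j-L/2|)^r\bigr),\qquad\frac1{a+j}\binom Lj\leq\frac1{L+1}\binom{L+1}{j+1}.$$
The $r$th absolute central moment of the binomial distribution on $L+1$ trials is $O(n^{r/2})$. So \eqref{eq:norm} gives $\sigma(D)=O(n^{a-1-r/2}\,2^n)=O(2^n/\sqrt n)$.
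\end{proof}

It remains to prove part (b). From now on we assume that $\reg(D)\leq3a-3$, and we put
$$b=a-1,\qquad r=2b,\qquad L=n+2b-1.$$
There are three ranges of $(a,n)$ to treat. When $n$ is large compared with $a$, we use a product of $2b$ of the polynomials $U_l$.

\begin{Lemma}\label{lem:large}
If $n\geq\max\{13,4a+1\}$, then $\sigma(D)\geq\frac32\cdot2^n$.
\end{Lemma}

\begin{proof}
For odd $l$, differentiating the definition of $U_l$ at $t=1$ gives $U_l(1)=l\binom{l-1}{(l-1)/2}$. Put $\mu(l)=U_l(1)/2^{l-1}$, so that $\mu(1)=1$ and $\mu(l+2)=\mu(l)(l+2)/(l+1)$. Since
$$(l+2)^2(2l+1)=(l+1)^2(2l+5)-1,$$
the ratio $\mu(l)^2/(2l+1)$ is decreasing. Its limit is $1/\pi$ by Stirling's formula, so
\begin{equation}\label{eq:mu}
\mu(l)^2\geq(2l+1)/\pi.
\end{equation}

Let $L'$ be the even number among $L-1$ and $L$. Since $L'\geq6b$, we can write $L'=l_1+\cdots+l_{2b}$ with odd integers $l_j\geq3$ that differ by at most $2$. The polynomial $U=(1+t)^{L-L'}\prod U_{l_j}$ is admissible. It is palindromic of degree $n-1$ with nonnegative coefficients, and $U(1)=2^{n-1}\prod\mu(l_j)$. Apply \eqref{eq:mid}, and bound the denominator of $F(\frac{n-1}2)$ by the inequality of arithmetic and geometric means. This gives
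\begin{equation}\label{eq:blocks}
\frac{\sigma(D)}{2^n}\geq\frac{4^b(2b)!}{b!}\cdot\frac{(n+2b)(n+2b+1)\cdots(n+3b)}{(n+4b+1)^{2b+1}}\prod_{j=1}^{2b}\mu(l_j).
\end{equation}

The numbers $2l_j+1$ have arithmetic mean at least $(n+3b-2)/b$, and the ratio of any two is at most $11/7$. By Kantorovich's inequality their harmonic mean, and hence their geometric mean, is at least $4\cdot7\cdot11/18^2=77/81$ times their arithmetic mean. As $77/(81\pi)>0.3$, inequalities \eqref{eq:mu} and \eqref{eq:blocks} yield
$$\frac{\sigma(D)}{2^n}\geq G(b,n):=\frac{(2b)!}{b!\,b^b}\,(1.2)^b\Bigl(\frac{n+3b-2}{n+4b+1}\Bigr)^b\prod_{i=0}^b\frac{n+2b+i}{n+4b+1}.$$
Each factor that involves $n$ increases with $n$.

Suppose that $b\geq3$, and recall that $n\geq4b+5$. We have $7b+3\geq0.8(8b+6)$. For $0\leq i\leq b$ we also have
$$(6b+5+i)(7b+5-i)\geq(6b+5)(7b+5)\geq0.81^2(8b+6)^2.$$
Therefore
$$G(b,n)\geq G(b,4b+5)\geq0.81\,\frac{(2b)!}{b!\,b^b}\,(0.7776)^b.$$
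The right side exceeds $1.69$ at $b=3$. Replacing $b$ by $b+1$ multiplies it by
$$0.7776\cdot\frac{4b+2}{b+1}\Bigl(1+\frac1b\Bigr)^{-b}\geq\frac{0.7776\cdot3.5}{e}=\frac{2.7216}e>1.$$
This settles $b\geq3$.

For $b\leq2$ we have $G(1,16)>1.506$ and $G(2,15)>1.56$. This leaves five pairs $(b,n)$, for which we evaluate the right side of \eqref{eq:blocks} and round down:
$$\begin{array}{c|ccccc}
(b,n)&(1,13)&(1,14)&(1,15)&(2,13)&(2,14)\\ \hline
(l_j)&(7,7)&(7,7)&(7,9)&(3,3,5,5)&(3,3,5,5)\\
\text{bound}&1.57&1.51&1.64&1.71&1.61
\end{array}$$
All of these exceed $3/2$.
\end{proof}

When $a$ is large compared with $n$, we use Chebyshev polynomials. They are a classical tool for estimating the coefficients of a polynomial with a zero of high order at $1$; see for instance \cite{BEK}.

\begin{Lemma}\label{lem:cheb}
If $a\geq3$ and $6\leq n\leq4a$, then $\sigma(D)\geq\frac32\cdot2^n$.
\end{Lemma}

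\begin{proof}
The numbers $d_1,\ldots,d_n$ lie in $[a,\nu a]$, where $\nu=3+(n-3)/a$. Let $p$ be the Chebyshev polynomial $T_{n-1}$ composed with an affine map from this interval onto $[-1,1]$, so that $|p(d_i)|\leq1$ for $i\geq1$. Lagrange interpolation gives $p(0)=\sum_{i=1}^n(-1)^{i-1}\pi_i(D)p(d_i)$. Hence
$$\sigma(D)\geq|p(0)|=T_{n-1}\Bigl(\frac{\nu+1}{\nu-1}\Bigr)\geq\frac12(2\rho)^{n-1},\qquad\text{where }\rho=\frac{\sqrt\nu+1}{2(\sqrt\nu-1)}.$$
It suffices to show that $\rho^{n-1}\geq6$. Note that $\rho$ decreases as $\nu$ increases.

We always have $\nu<7$, so $\rho>1.107$. As $1.107^{18}>6$, this covers $n\geq19$. For $13\leq n\leq18$, the bound $a\geq\lceil n/4\rceil$ gives $\nu\leq25/4$. Then $\rho\geq7/6$, and $(7/6)^{12}>6$. For $n=6,\ldots,12$ we use $\nu\leq(n+6)/3$, which shows that $\rho$ is at least
$$1.5,\quad1.42,\quad1.36,\quad1.30,\quad1.26,\quad1.22,\quad1.18$$
respectively. In each case the $(n-1)$st power exceeds $6$.
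\end{proof}

Seven pairs $(a,n)$ are left, and three explicit polynomials handle them.

\begin{Computation}\label{comp:small}
If $a=2$ and $6\leq n\leq12$, then $\sigma(D)\geq\frac32\cdot2^n$.
\end{Computation}

\begin{proof}
Here $r=2$, $L=n+1$, and
$$F(x)=\frac{2(n+2)(n+3)}{(x+2)(x+3)(x+4)},\qquad F\bigl(\tfrac{n-1}2\bigr)=\frac{16(n+2)}{(n+5)(n+7)}.$$
For $l=6,8,10$, let $V_l$ be the palindromic polynomial of degree $l-1$ given below. In each case we list the first half of the coefficients.
$$\begin{array}{c|l|l|l|c}
l&V_l&(1-t)^2V_l&(1+t)^{l+1}&V_l(1)\\ \hline
6&1,9,38&1,7,21,-29&1,7,21,35&96\\
8&1,11,57,183&1,9,36,80,-126&1,9,36,84,126&504\\
10&1,13,80,312,774&1,11,55,165,230,-462&1,11,55,165,330,462&2360
\end{array}$$
The table shows that $U=(1+t)^{n-l}V_l$ is admissible for $n\geq l$. Using \eqref{eq:dual} for $n=6,7$ and \eqref{eq:mid} for $n\geq8$, we obtain the following lower bounds.
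$$\begin{array}{c|ccccccc}
n&6&7&8&9&10&11&12\\ \hline
l&6&6&8&8&10&10&10\\
\text{bound for }\sigma(D)-1&103&202&413&792&1776&3408&6546\\
\frac32\cdot2^n&96&192&384&768&1536&3072&6144
\end{array}$$
In every column the bound exceeds $\frac32\cdot2^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}\,{\rm(b)}]
Let $n\geq6$. If $a=2$, apply Computation \ref{comp:small} for $n\leq12$ and Lemma \ref{lem:large} for $n\geq13$. If $a\geq3$, apply Lemma \ref{lem:cheb} for $n\leq4a$ and Lemma \ref{lem:large} for $n\geq4a+1\geq13$.
\end{proof}

\end{document}
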